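# Cribbing through Feedback: Gaussian Multiple Access with Unequal Powers and the Failure of its Broadcast Dual

Claude

*Autonomous unpublished manuscript*

**Abstract.** With output feedback, each encoder of a Gaussian multiple access channel (MAC) cribs a noisy sum of the other inputs. Beyond two users, exact capacity results for this model have concerned the sum rate at equal powers. We find exact boundary points of the capacity region for every number of users and every power vector, and a two-dimensional piece of the boundary for three users. We obtain the exact sum capacity for an open set of three-user power vectors, and for any fixed set of power levels shared by sufficiently many users. We then turn to the dual broadcast channel. At low power, feedback lets it carry independent messages below the Shannon limit of −1.59 dB per bit, already with two receivers. Hence MAC–broadcast duality fails with feedback, and linear-feedback codes do not achieve the capacity of the Gaussian broadcast channel.

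## I. Introduction

Terminals that overhear one another can cooperate without a dedicated link. Willems and van der Meulen [1] formalized this as *cribbing*. Asnani, Permuter and Weissman [2] let one terminal observe a deterministic function of another's symbols, solved the resulting successive refinement and MAC problems, and showed that the two are dual. Kopetz, Permuter and Shamai [3] added rate-limited links to that model. These results raise two questions: what cooperation is worth when the crib is noisy, and whether duality survives it. We study both in the basic Gaussian model, where the crib arrives through feedback.

For the two-user Gaussian MAC with feedback, Ozarow [4] found the capacity region. Kramer [5] designed a code for any number of users with equal powers. Ardestanizadeh, Wigger, Kim and Javidi [6] proved it sum-rate optimal among linear codes, and Sula, Gastpar and Kramer [7] among all codes. Their converse uses the dependence balance of Hekstra and Willems [8], which Kramer and Gastpar [9] and Gohari and Kramer [10] extended to many users. To our knowledge, no matching code was known for three or more users with unequal powers.

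Without feedback, the Gaussian broadcast channel (BC) has the same capacity region as the MAC with a sum power constraint, as shown by Jindal, Vishwanath and Goldsmith [11]. With feedback its capacity has been open since Ozarow and Leung [12]. Their linear code was improved by Elia [13] and by Ardestanizadeh, Minero and Franceschetti [14]. Belhadj Amor, Steinberg and Wigger [15] proved that the duality extends to linear-feedback codes. Whether it extends to all codes has, to our knowledge, remained open.

We contribute a result on each side.

1. *Cooperating encoders.* We build feedback codes from holomorphic maps of a Riemann surface onto the disk. These codes compose, so a group of users can act as one user of a larger code. Together with a new three-user construction, this meets a closed-form outer bound at unequal powers.

2. *Overhearing decoders.* We show that the duality is false. A packet sent with slightly too little energy is sometimes decoded by the wrong receiver, and the sender can profit from this.

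The full capacity regions remain undetermined, both for the MAC with three or more users and for the BC.

Section II defines the problems and lists the results. Section III treats the MAC, and Section IV gives special cases. Section V treats the broadcast dual, and Section VI concludes.

## II. Problem Definitions and Main Results

Logarithms are natural, $[K]=\{1,\dots,K\}$, and $\mathbb D$ is the open unit disk. All noises are independent standard Gaussians, with density $\varphi$ and distribution function $\Phi$. The messages $M_k$ are independent, and $M_k$ is uniform on $\lceil e^{nR_k}\rceil$ values.

**Definition 1.** The MAC is $Y_t=\sum_kX_{k,t}+Z_t$. In a feedback code, $X_{k,t}$ is a function of $(M_k,Y^{t-1})$, with $\sum_{t\le n}\mathsf EX_{k,t}^2\le nP_k$. The decoder estimates all messages from $Y^n$.

By subtracting its own input, Encoder $k$ cribs $\sum_{j\ne k}X_{j,t}+Z_t$ strictly causally.

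**Definition 2.** The BC is $Y_{k,t}=X_t+Z_{k,t}$, $k\in[K]$. In a feedback code, $X_t$ is a function of all messages and all past outputs, with $\sum_{t\le n}\mathsf EX_t^2\le nP$. Decoder $k$ estimates $M_k$ from $Y_k^n$.

**Definition 3.** The capacity region is the closure of the set of rate tuples that admit codes with vanishing error probability. The sum capacities are $C_{\rm MAC}(P_1,\dots,P_K)$ and $C_{\rm BC}(K,P)$.

For positive rates and nonempty $S\subseteq[K]$, write $R_S=\sum_{k\in S}R_k$, $R=R_{[K]}$, $r_k=e^{-R_k}$ and $r=e^{-R}$. Define the *amplitudes*
$$
\alpha_k=\sqrt{\frac{P_k}{e^{2R_k}-1}},\qquad 
\alpha_S=\frac{\sum_{k\in S}\alpha_k\sinh R_k}{\sinh R_S}. \tag{1}
$$

**Table I. Main results**

| Setting | Result |
|---|---|
| MAC, any $K$ and powers | Outer bound $\alpha_S\ge1$ (Theorem 1), attained at explicit points (Theorems 2, 3) |
| MAC, three users | An open piece of the surface $\alpha_{[3]}=1$ is boundary (Theorem 3) |
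| MAC, unequal powers | Exact sum capacity in three regimes (Theorem 4) |
| BC, any $K\ge2$, low power | Sum capacity exceeds that of the dual MAC (Theorem 5) |

We use three standard facts. A map is *proper* if preimages of compact sets are compact.

**Lemma 1** (Myrberg's formula, [16, Ch. XI]). *A connected Riemann surface with a nonconstant bounded holomorphic function has a Green function $G$ and a holomorphic universal covering $\tau$ by $\mathbb D$. Moreover $G(\tau(0),x)=\sum_{\tau(z)=x}\log(1/|z|)$.*

**Lemma 2** (Normalization, [17]). *An irreducible one-dimensional analytic set is the image of a connected Riemann surface under a proper holomorphic map.*

**Lemma 3** (Binning, [18]). *Let $(A_i,Y_i)$ be i.i.d., with $A_i$ finite-valued. For every $\epsilon>0$, a hash of $m(H(A|Y)+\epsilon)$ nats suffices to recover $A^m$ from $Y^m$ with vanishing error probability.*

## III. Multiple Access with Cribbing through Feedback

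### A. Outer Bound

**Theorem 1.** *Every tuple in the MAC capacity region satisfies, for all $S\subseteq[K]$,*
$$
2\sinh R_S\le\sum_{k\in S}\sqrt{P_k(1-e^{-2R_k})}. \tag{2}
$$
*For positive rates this says $\alpha_S\ge1$.*

This is a dependence-balance bound in the sense of [7]–[10]. We prove it by monotone transport to a Gaussian, as in Talagrand's inequality [19].

*Proof.* Consider one channel use $Y=X+Z$, where $X=\sum_{k\in S}X_k$, each $X_k$ is a function of $M_k$, and the messages have an arbitrary joint law. Let $F_Y$ be the distribution function of $Y$, and put $g=\Phi^{-1}\circ F_Y$. Then $\xi=g(Y)$ is standard Gaussian, and $g(y)-y$ is bounded.

The function $J=\varphi\circ\Phi^{-1}$ is concave, since $J''=-1/J$. Hence
$$
F_Y'(y)=\mathsf EJ(\Phi(y-X))\le J(F_Y(y)),
$$
which says $0<g'\le1$. Put $L=-\log g'(Y)\ge0$. A change of variables gives $\mathsf EL=h(Y)-h(Z)=I(M_S;Y)$. Now
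$$
\mathsf E[\xi X]=\mathsf E[\xi Y]-\mathsf E[\xi Z]
\overset{(a)}{=}\mathsf E\Big[\frac1{g'(Y)}-g'(Y)\Big]
\overset{(b)}{\ge}2\sinh I(M_S;Y),
$$
where (a) is Gaussian integration by parts in $\xi$ and in $Z$, and (b) is convexity of $\sinh$ on $[0,\infty)$.

Also $h(\xi|M_k)\le\frac12\log\big(2\pi e\,\mathsf E(\xi-\lambda X_k)^2\big)$ for every $\lambda$. Optimizing over $\lambda$ bounds $\mathsf E[\xi X_k]$, and summing over $k$ gives
$$
2\sinh I(M_S;Y)\le\sum_{k\in S}\sqrt{\mathsf EX_k^2\,\big(1-e^{-2I(M_k;Y)}\big)}. \tag{3}
$$

Apply (3) at time $t$, conditionally on each value of $(M_{S^c},Y^{t-1})$, after subtracting the known inputs. Average over these values and over $t$. The left side is convex and increasing, while $(p,i)\mapsto\sqrt{p(1-e^{-2i})}$ is concave and increasing. Finally, $I(M_k;Y^n|M_{S^c})\le nR_k+o(n)$, and Fano's inequality gives $I(M_S;Y^n|M_{S^c})\ge nR_S-o(n)$. ∎

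### B. Achievability

**Definition 4.** A list $(R_k,\alpha_k)_{k\in S}$ of pairs of positive numbers is *matched* if there are a connected Riemann surface $\mathcal M$, a point $o\in\mathcal M$, and proper holomorphic maps $B_k:\mathcal M\to\mathbb D$ with $B_k(o)=r_k$, such that
$$
\sum_{k\in S}\frac{\alpha_k}{B_k}-\frac{\alpha_S}{\prod_{k\in S}B_k}\quad\text{is constant.} \tag{4}
$$

Scaling all amplitudes by one factor preserves this property.

**Theorem 2.** *If $(R_k,\alpha_k)_{k\in[K]}$ is matched and $\alpha_{[K]}=1$, then $(R_1,\dots,R_K)$ lies on the boundary of the capacity region at powers $P_k=\alpha_k^2(e^{2R_k}-1)$.*

*Proof.*

*Achievability.* As in Schalkwijk–Kailath coding [20] and its control interpretation [13], each encoder runs an unstable filter on the feedback and places its message in the unstable modes. Identity (4) makes the closed loop stable, and the zeros of $B_k$ carry the rate of user $k$. We combine pairs of real channel uses into complex ones, and write sequences as power series in $w$.

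- *Code design.* Take $\tau$ from Lemma 1 with $\tau(0)=o$, and fix $0<\rho<1$. Put $f_k(w)=B_k(\tau(\rho w))$ and $f=\prod_kf_k$. These functions are holomorphic near the closed disk and have modulus below one on it. Define
$$
H_k=r\alpha_k\Big(\frac1{r_k}-\frac1{f_k}\Big).
$$
Then $H_k(0)=0$, and (4) gives $1-\sum_kH_k=r/f$. No two of the $f_k$ share a zero, since there $1/f$ would have a pole of higher order than every $1/f_k$.

- *Encoding.* Encoder $k$ maps its message to a polynomial $Q_k$, specified below, and sends the first $n$ coefficients of
$$
X_k=Q_k/f_k+H_kY.
$$
This uses only past outputs. Solving the loop gives
$$
Y=\frac1r\Big(fZ+\sum_j\frac f{f_j}Q_j\Big). \tag{5}
$$
Let $z\in\mathbb D$ be a zero of $f_k$, of multiplicity $m_z$. By (5), the derivatives $Y^{(i)}(z)$, $0\le i<m_z$, depend only on $Q_k$. Since $f/f_k$ is nonzero at $z$, Hermite interpolation lets the encoder prescribe all these values, at all such $z$, with a polynomial of fixed degree. It chooses each value from a grid in the unit square with spacing $(|z|e^\epsilon)^n$, for a small $\epsilon>0$. The coefficients of $Q_k$ are bounded uniformly in $n$.

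- *Power analysis.* We have
$$
X_k=\alpha_k\frac f{f_k}\Big(\frac{f_k}{r_k}-1\Big)Z+\sum_jT_{kj}Q_j .
$$
For $j\ne k$, the function $T_{kj}=\alpha_k(1/r_k-1/f_k)f/f_j$ is holomorphic near the closed disk. So is $T_{kk}=f/(rf_k)-\sum_{j\ne k}T_{jk}$. The messages therefore contribute bounded total energy. With $\|\cdot\|$ the $L^2$ norm on the circle, the noise contributes power at most
$$
\alpha_k^2\|f_k/r_k-1\|^2=\alpha_k^2\big(\|f_k\|^2/r_k^2-1\big)<P_k
$$
per real channel use.

- *Decoding.* The decoder evaluates the derivatives of the truncated series $\sum_{t<n}Y_tw^t$ at each $z$, and rounds to the grid. By (5), $\mathsf E|Y_t|^2$ is bounded, so the truncation error has mean square $O(n^{2m_z}|z|^{2n})$. The error probability vanishes by Chebyshev's inequality.

- *Rate analysis.* As $\epsilon\to0$, user $k$ obtains $\sum_zm_z\log(1/|z|)$ nats per real channel use. As $\rho\to1$, this increases to $\sum_xG(o,x)$ by Lemma 1. Here $x$ runs over the finitely many zeros of $B_k$, with multiplicity. The function $-\log|B_k|-\sum_xG(\cdot,x)$ is harmonic on $\mathcal M$. It vanishes at infinity, because $B_k$ is proper and $0<G(\cdot,x)\le-\log|B_k|$. It is therefore zero, and the rate tends to $-\log r_k=R_k$.

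*Converse.* Equality holds in (2) for $S=[K]$. Multiplying all rates by any $\lambda>1$ multiplies the left side by more than $\lambda$ and the right side by at most $\lambda$. ∎

### C. Boundary Points

It remains to find matched lists. The next three lemmas are proved in Appendix A.

**Lemma 4** (Known codes). *The following lists are matched: (a) any number of users with equal rates and equal amplitudes; (b) two users with equal amplitudes.*

These correspond to the codes of Kramer and of Ozarow.

**Lemma 5** (Composition). *Let $S_1,\dots,S_m$ partition $S$. If each $S_j$ is matched, and the list $(R_{S_j},\alpha_{S_j})_{j\le m}$ is matched, then $S$ is matched.*

**Lemma 6** (Three users). *Let $\alpha_{[3]}=1$ and $\gamma=\sum_k\alpha_kr_k-r$. Suppose that for every ordering $(i,j,k)$ of the users and every $|\zeta|=1$,*
$$
\Big|\,|\gamma-\alpha_k\zeta|^2+\alpha_i^2-\alpha_j^2-1\Big|
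<2\,\big|\alpha_i(\gamma-\alpha_k\bar\zeta)-\alpha_j\zeta\big|. \tag{6}
$$
*Then the list is matched. Condition (6) is open. It holds when the three rates are equal and the three amplitudes are equal. It also holds whenever*
$$
\alpha_i+\alpha_j-\alpha_k>1+|\gamma|\quad\text{for every ordering.} \tag{7}
$$

**Theorem 3.**

*(a) Fix $K\ge2$ and positive powers, in any order. Given $a_1$, put $R_1=\frac12\log(1+P_1/a_1^2)$, and for $m=2,\dots,K$ put*
$$
R_m=\tfrac12\log\Big(1+\frac{P_m}{a_{m-1}^2}\Big),\qquad
a_m=a_{m-1}\frac{\sinh R_{[m-1]}+\sinh R_m}{\sinh R_{[m]}}.
$$
*Some $a_1>1$ gives $a_K=1$, and the resulting rates lie on the boundary of the capacity region.*

*(b) For $K=3$, every point of the surface $\alpha_{[3]}=1$ that satisfies (6) lies on the boundary.*

*Proof.* (a) The number $a_K$ is continuous in $a_1$. It is below one at $a_1=1$, and it tends to infinity with $a_1$, because all rates then tend to zero. By induction, $\alpha_{[m]}=a_m$ and $\alpha_m=\alpha_{[m-1]}$. Lemmas 4(b) and 5 show that every $[m]$ is matched, so Theorem 2 applies.

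(b) Combine Lemma 6 with Theorem 2. ∎

### D. Sum Capacity

**Theorem 4.** *For positive powers there is a unique $a>0$ such that the rates*
$$
R_k=\tfrac12\log\frac{1+\sqrt{1+4P_k/a^2}}2
\quad\text{satisfy}\quad a\sum_k(e^{2R_k}-1)=2\sinh R. \tag{8}
$$
*Call their sum $C^*$. Then $C_{\rm MAC}\le C^*$, with equality in each of these cases.*

*(a) $K=3$, and the powers lie in a neighborhood of $(P,P,P)$, for any $P>0$.*

*(b) $K=3$ and $P_k=t\pi_k$, where the numbers $\pi_k^{1/4}$ satisfy the strict triangle inequalities and $t$ is large enough. This includes all power ratios below 16.*

*(c) The powers take finitely many fixed values, each held by at least a fixed positive fraction of the users, and $K$ is large enough.*

*Proof.*

*Converse.* Let $\psi(R)$ be the maximum of $\sum_k\sqrt{P_k(1-e^{-2R_k})}$ over nonnegative rates with sum $R$. Each summand is strictly concave, with infinite slope at zero. So the maximizer is unique and equalizes the derivatives, which are $\alpha_kr_k$. Calling their common value $a$ gives the first formula in (8).

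The function $\psi$ is concave and bounded, with $\psi(0)=0$ and infinite slope at zero. Hence $\psi(R)=2\sinh R$ has exactly one positive root, and this is the second formula in (8). Theorem 1 gives $C_{\rm MAC}\le C^*$.

*Achievability.* The rates (8) have $\alpha_k=ae^{R_k}$ and $\alpha_{[K]}=1$. We must show that they are matched.

(a) By uniqueness, the rates depend continuously on the powers. Condition (6) is open and holds at equal powers.

(b) As $t\to\infty$ we have $R\to\infty$, and $e^{2R_k}(e^{2R_k}-1)$ is proportional to $\pi_k$. So every $e^{R_k}$ tends to infinity, asymptotically in proportion to $\pi_k^{1/4}$. Also $a\sim e^R/\sum_ke^{2R_k}\to\infty$. Since $\gamma=3a-r$, condition (7) holds as soon as $a\ge1$ and $e^{R_i}+e^{R_j}-e^{R_k}\ge4$ for every ordering.

(c) We arrange groups of equal users in a balanced ternary tree, and apply Lemmas 5 and 6 at each node. Appendix B gives the details. ∎

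## IV. Special Cases

### A. Equal Powers

By Lemma 4(a), the bound of Theorem 4 is attained. The sum capacity $C$ solves
$$
2\sinh C=K\sqrt{P(1-e^{-2C/K})}.
$$
This recovers the theorem of [7].

### B. Two Users

Theorem 3(a) gives Ozarow's sum-rate point, at which $\alpha_1=\alpha_2$. For $P_1\ne P_2$ it differs from (8), so $C_{\rm MAC}<C^*$. Some hypothesis in Theorem 4 is therefore necessary.

### C. Numerical Example

Let $a=(210-\frac1{210})/107$ and
$$
(P_1,P_2,P_3)=a^2(600,1260,2352)\approx(2311,4853,9059).
$$
Then (8) holds with $(e^{R_1},e^{R_2},e^{R_3})=(5,6,7)$, and so does (7). The feedback sum capacity is exactly $\log210\approx5.347$ nats. Without feedback it is about $4.847$.

## V. Dual Broadcast Setting

Taking $S=\{k\}$ in (2) gives $R_k\le\frac12\log(1+P_k)$. Thus
$$
C_{\rm MAC}(P_1,\dots,P_K)\le P/2\quad\text{whenever }\textstyle\sum_kP_k=P. \tag{9}
$$
This is the Shannon limit $E_b/N_0\ge-1.59$ dB. Duality would impose the same limit on the BC.

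**Theorem 5.** *Let $g_K=\liminf_{P\to0}C_{\rm BC}(K,P)/(P/2)$. Then*
$$
g_K>1\ \text{ for every }K\ge2,\qquad \liminf_{K\to\infty}g_K\ge\frac2{\sqrt3}.
$$

*Proof.* We first describe the idea. Each packet is sent with too little energy, and its owner later receives a hash that fills the gap. A receiver with favorable noise may decode another user's packet in the meantime. Hashes of packets overheard in opposite directions can then share one transmission.

Combining overheard data in this way is known for erasure channels [21] and in general feedback schemes [22]. Here the overhearing comes from fluctuations of the Gaussian likelihood ratio. We must show that it saves more energy than it wastes.

Fix an integer $N$, put $\ell=\log N$, and fix $0<E<\ell$. Each user has $m$ independent packets, uniform on $[N]$.

- *First phase.* Each packet $A$ gets $N$ channel uses of its own. The sender transmits $\sqrt{2E}$ in position $A$ and zero elsewhere. Every receiver guesses the position of its largest output.

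- *Helpers.* Through feedback, the sender knows who guessed correctly. For a packet of user $k$, let $J$ be the correct guesser other than $k$ whose output in position $A$ is largest. Put $J=0$ if there is none, and let $q=\Pr(J\ne0)$. By symmetry, $\Pr(J=j)=q/(K-1)$ for each $j\ne k$. Also $J$ is independent of the pair formed by $A$ and the outputs of user $k$.

- *Second phase.* Let $h$ be the conditional entropy of a packet given its owner's $N$ outputs. For each $k$ and $j$, the sender hashes the packets of user $k$ that have $J=j$, as in Lemma 3. It then broadcasts a common message with three parts: all values of $J$; all hashes with $j=0$; and, for each pair $\{j,k\}$, the XOR of the hashes for $(k,j)$ and $(j,k)$. With probability tending to one, this fits in
$$
mK\big[\log K+(1-q/2)h+\epsilon\big]
$$
nats. An ordinary low-power code delivers it to all receivers at energy $2+\epsilon$ per nat.

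- *Decoding.* Receiver $k$ knows every packet for which it is the helper. It removes those hashes from the XORs, and recovers its own packets by Lemma 3.

- *Energy analysis.* At any one receiver, put $W_b=\sqrt{2E}\,Y_b-E$ for $b\in[N]$. Given $A$, these variables are independent. The variable $W=W_A$ is $\mathcal N(E,2E)$, and $\mathsf Ee^{W_b}=1$ for $b\neq A$. By Jensen's inequality,
$$
h=\mathsf E\log\sum_be^{W_b-W}\le\mathsf E\log(1+e^{\ell-W})
\le\ell-E+\log2+\mathsf E(W-\ell)^+ .
$$
By Markov's inequality, all wrong positions have $W_b<\ell+1$ with probability at least $1-e^{-1}$. So each receiver guesses correctly with probability at least
$$
p=(1-e^{-1})\Pr(W>\ell+1),
$$
and $q\ge1-(1-p)^{K-1}\ge p$. As $\epsilon\to0$, the energy per packet is therefore at most $2\kappa$, where
$$
\kappa=\ell+\log(2K)+\mathsf E(W-\ell)^+-\frac q2(\ell-E). \tag{10}
$$
The scheme lasts $O(m)$ channel uses, so idling adapts it to any small enough $P$. Hence $g_K\ge\ell/\kappa$.

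For fixed $K$, choose $E$ so that $\ell=E+2\sigma$, where $\sigma=\sqrt{2E}$, and let $N\to\infty$. Then
$$
\mathsf E(W-\ell)^+=\sigma\big[\varphi(2)-2(1-\Phi(2))\big]<0.0085\,\sigma,
$$
while $p\to(1-e^{-1})(1-\Phi(2))>0.0143$. For large $N$, (10) gives $\kappa\le\ell+\log(2K)-0.0058\,\sigma<\ell$.

For growing $K$, fix $0<\eta<1$ and choose
$$
\ell=\sqrt3E,\qquad E\sim\frac{2(1-\eta)\log K}{2-\sqrt3}.
$$
The Gaussian tail gives $p=K^{-1+\eta+o(1)}$. So $q\to1$, and also $\mathsf E(W-\ell)^+\to0$. Thus
$$
\frac\kappa E\to\frac{1+\sqrt3}2+\frac{2-\sqrt3}{2(1-\eta)}.
$$
Letting $\eta\to0$ gives $\ell/\kappa\to2/\sqrt3$. ∎

**Corollary 1.** *For every $K\ge2$ and all small enough $P$, the BC feedback capacity region is not contained in that of the dual MAC. For $K=2$, linear-feedback codes do not achieve the BC sum capacity.*

*Proof.* The first claim follows from (9) and Theorem 5. By [15], the linear-feedback region of the two-user BC is the union of the MAC feedback capacity regions over $P_1+P_2=P$. So it also obeys (9). ∎

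**Note 1.** With enough receivers, Theorem 5 gives reliable communication at $E_b/N_0=-2.2$ dB. For two receivers the proven gain is a small constant factor, which we have not optimized.

## VI. Conclusion

We studied noisy cribbing through feedback in Gaussian networks. For the MAC, composable codes meet a closed-form outer bound and give exact capacity results at unequal powers. For the BC, receivers that overhear one another's packets beat a limit that no code for the dual MAC can beat. The duality known for linear-feedback codes therefore does not extend to capacity. The rest of the MAC boundary and the exact values of $g_K$ remain open.

## Appendix A. Proofs of Lemmas 4–6

*Proof of Lemma 4.* Take $\mathcal M=\mathbb D$ and $o=0$.

(a) For $m$ users with $r_k=s$, put $\theta=e^{2\pi i/m}$ and $B_k=(s-\theta^kw)/(1-s\theta^kw)$. Both $\sum_k1/B_k$ and $1/\prod_kB_k$ are rational functions of $w^m$ whose only pole is a simple one at $s^m$. So the first minus a multiple of the second is constant.

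(b) Put $B_1=(r_1-w)/(1-r_1w)$ and $B_2=(r_2+w)/(1+r_2w)$. Each takes the value $c=(r_1+r_2)/(1+r_1r_2)$ at the zero of the other. So $1/B_1+1/B_2-c/(B_1B_2)$ has no poles on the sphere and is constant.

In both cases $B_k(\infty)=1/r_k$. Comparing $w=0$ with $w=\infty$ shows that the coefficient is the one required in (4). ∎

*Proof of Lemma 5.* Let $F_1,\dots,F_m$ be the maps for the outer list, on $(\mathcal M,o)$. Let $B_k$, $k\in S_1$, be the maps for $S_1$, on $(\mathcal M',o')$. Their product $B'$ is proper, and $B'(o')=F_1(o)$.

The set $\{(x,x'):F_1(x)=B'(x')\}$ is an analytic curve through $(o,o')$, and both of its projections are proper. Apply Lemma 2 to an irreducible component through that point, and pull all maps back to the resulting surface. They remain proper, and now $F_1=\prod_{k\in S_1}B_k$.

Repeat this for $S_2,\dots,S_m$. Adding the inner identities (4) to the outer one cancels the terms $\alpha_{S_j}/F_j$. By (1), the amplitude of the outer list is $\alpha_S$, so (4) holds for $S$. ∎

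*Proof of Lemma 6.* Define
$$
F=\gamma-\sum_k\alpha_kb_k+b_1b_2b_3,\qquad
F^*=b_1b_2b_3\,F(1/b_1,1/b_2,1/b_3),
$$
and let $V=\{b\in\mathbb D^3:F=F^*=0\}$. The point $(r_1,r_2,r_3)$ lies in $V$, by the definition of $\gamma$ and the equation $\alpha_{[3]}=1$. We show that $V$ leaves the polydisk only through the torus. Such sets are the distinguished varieties of Agler and McCarthy [23].

Suppose $F=F^*=0$ and $b_3=\zeta$, with $|\zeta|=1$. Put $c=\gamma-\alpha_3\zeta$. The two equations read
$$
(c-\alpha_1b_1)+(\zeta b_1-\alpha_2)b_2=0,\qquad
(\bar\zeta-\alpha_2b_1)+(\bar cb_1-\alpha_1)b_2=0 .
$$
Eliminating $b_2$ gives
$$
ub_1^2-vb_1+\bar u=0,\qquad u=\alpha_1\bar c-\alpha_2\zeta,\quad v=|c|^2+\alpha_1^2-\alpha_2^2-1. \tag{11}
$$
Condition (6) says $|v|<2|u|$. Both roots of (11) then have modulus one. The same argument applies to every ordered pair of coordinates, so each coordinate is a proper map from $V$ to $\mathbb D$.

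The fibers of these maps are compact analytic subsets of $\mathbb C^3$, hence finite. As $V$ is cut out by two equations, all its components have dimension one. Lemma 2 supplies the surface, and $F^*=0$ is (4).

Condition (6) is open because the circle is compact. We now check the two sufficient conditions.

*Condition (7).* For $|b|=1$,
$$
v-2\,\mathrm{Re}(ub)=|c-\alpha_1b|^2-|\zeta b-\alpha_2|^2 .
$$
Since $\big||c|-\alpha_3\big|\le|\gamma|$, condition (7) gives $|c|+\alpha_1>\alpha_2+1$ and $\big||c|-\alpha_1\big|<\alpha_2-1$. So the right side takes both signs on the circle, which forces $|v|<2|u|$.

*The symmetric case.* If all rates equal $y$ and all amplitudes equal $\alpha$, then
$$
\gamma=2\cosh y>2,\qquad \alpha=(\gamma^2-1)/3. \tag{12}
$$
In particular $\alpha>1$ and $\gamma<\alpha+1$. So $u=\alpha(\gamma-\alpha\bar\zeta-\zeta)$ is never zero. The maps of Lemma 4(a) satisfy $F^*=0$, and on $|w|=1$ they satisfy $F=0$ by conjugation. Choose $w$ with $B_3(w)=\zeta$. Then $B_1(w)$ and $B_2(w)$ are distinct roots of (11) of modulus one, which requires $|v|<2|u|$. ∎

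## Appendix B. Proof of Theorem 4(c)

Use the rates (8), and let $K\to\infty$. The sum $R$ is at least the sum capacity without feedback, and $2\sinh R\le\sum_k\sqrt{P_k}$. So $R=\Theta(\log K)$.

The function $x\mapsto e^{2x}(e^{2x}-1)$ is convex and vanishes at zero. Hence the ratios of the $R_k$ are bounded by those of the $P_k$, and $R_k=\Theta(\log K/K)$. Since $\alpha_k=ae^{R_k}$, we get, uniformly in $S$,
$$
\alpha_S=(1+o(1))\,a\,\frac{R_S}{\sinh R_S}. \tag{13}
$$

Let $N$ be the power of three with $x=R/N\in[2,6)$. Let $T_c$ be the total rate at power level $c$, so that $T_c=\Theta(N)$. Choose integers $N_c$ with sum $N$ and $|N_c-T_c/x|<1$. Split the users at level $c$ into $N_c$ cells whose sizes differ by at most one. Each cell is matched by Lemma 4(a). Its rate is $x_c+O(\log K/K)$, where $x_c=T_c/N_c=x+O(1/N)$.

Number the cells consecutively, level by level. The nodes at depth $d$ of our tree are the residue classes of cell numbers modulo $3^d$. Such a node contains $N_c/3^d+\theta_c$ cells of level $c$, where $|\theta_c|\le1$ and $\sum_c\theta_c=0$. Uniformly over nodes, its rate is therefore
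$$
\frac R{3^d}+\sum_c\theta_cx_c+O\Big(\frac{N\log K}K\Big)=\frac R{3^d}+o(1).
$$

So the three children of any node have rates $y+o(1)$, for some $y\ge2$. Divide their amplitudes by that of the parent, and put $\Gamma=2\cosh y>7$. By (12) and (13), the normalized amplitudes are $(1+o(1))(\Gamma^2-1)/3$, and $\gamma=(1+o(1))\Gamma$. Since $(\Gamma^2-1)/3>2(\Gamma+1)$, condition (7) holds at every node for large $K$. Applying Lemmas 6 and 5 from the cells up to the root shows that $[K]$ is matched. ∎
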